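\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{defn}[thm]{Definition}

\newcommand{\f}{\mathcal{F}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\s}{\mathcal{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\mn}{\medskip\noindent}

\title{The Tur\'an Problem for Expanded Hypergraphs with Unbounded Centers,\\ and a Frankl--R\"odl Theorem for Arbitrary Venn Diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\h$ be a $k$-uniform hypergraph with a bounded number of edges, and suppose that exactly $t$ vertices lie in all of them. When only boundedly many vertices lie in more than one edge, theorems of Frankl--F\"uredi and Keller--Lifshitz show that the largest $\h$-free families on $n$ points have density of order $(k/n)^{t+1}$.

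We show that, up to a constant factor in the exponent, this law holds however large the overlaps are. The extremal density is $(k/n)^{\Theta(t+1)}$, uniformly in $n,k,t$ and $\h$, whenever $n\ge(1+\delta)|V(\h)|$ and $\h$ is the expansion of a $(1-\delta)k$-partite hypergraph. Neither hypothesis can be dropped.

In particular, we obtain a Frankl--R\"odl theorem for Venn diagrams with empty or tiny cells. Forbidding one diagram forces exponentially small density as soon as the kernel, the private parts of the sets, and the uncovered part have linear size. The Erd\H{o}s--Szemer\'edi sunflower conjecture, recently proved by Buci\'c, He and Lee, corresponds to the case in which all other cells are empty.
\end{abstract}

\section{Introduction and Review}

\subsection{Background}

For a $k$-uniform hypergraph $\h$, let $\ex(n,\h)$ be the largest size of a family $\f\subseteq\binom{[n]}{k}$ containing no copy of $\h$, and write
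\[
\pi(n,\h)=\ex(n,\h)\Big/\binom nk .
\]
The \emph{kernel} of $\h$ is the intersection of its edges. The \emph{center} is the set of vertices of degree at least two, and the other vertices are \emph{private}. Thus $\h$ is the \emph{expansion} of its trace on the center. Many classical questions of extremal set theory ask for $\ex(n,\h)$ when $\h$ has few edges and many private vertices (see~\cite{MV}). Examples are the Erd\H{o}s--Ko--Rado problem, the Erd\H{o}s--S\'os forbidden intersection problem and the Duke--Erd\H{o}s sunflower problem~\cite{DE}.

One construction is always available. If the kernel has size $t$, then the family of all sets containing $t+1$ fixed points is $\h$-free, and its density is about $(k/n)^{t+1}$. Two separate lines of work suggest that this is roughly the truth.

\mn\textbf{Bounded centers.} Frankl and F\"uredi~\cite{FF} used the delta-system method to show that $\pi(n,\h)=\Theta((k/n)^{t+1})$ when $\h$ is fixed, $k$ is large compared with the center, and $n\to\infty$. With their junta method, Keller and Lifshitz~\cite{KL} extended this to all $C<k<n/C$, and obtained structural and exact results. Their constant $C$ depends on the size of the center. Quantitative versions were proved by Keevash, Lifshitz, Long and Minzer~\cite{KLLM2} and, for sunflowers, by Kupavskii and Noskov~\cite{KN}. In these results too, $n/k$ must grow with the center.

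\mn\textbf{Linear centers.} At the other extreme, let $k$ and the center have size linear in $n$. Frankl and R\"odl~\cite{FR} proved that $\pi(n,\h)$ is exponentially small if \emph{every} cell of the Venn diagram of $\h$ has linear size (see also~\cite{KeL}). Empty cells are much harder. The Frankl--R\"odl argument allows each edge to come from a different family, and that version fails already for a sunflower with three petals: take two families whose sets contain the point $1$, and a third whose sets avoid it.

Even the existence of \emph{some} sunflower in every family of size $(2-\epsilon)^n$ was a long-standing conjecture of Erd\H{o}s and Szemer\'edi~\cite{ES}. For three petals it follows from the solution of the cap set problem (see~\cite{ASU,NS}). For more petals it was proved in October 2026 by Buci\'c, He and Lee~\cite{BHL}.

\medskip
This leaves the general question. For a given number of edges, does the size of the kernel govern the Tur\'an number, whatever the rest of the center looks like?

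\subsection{Our results}

We answer this question affirmatively, up to a constant factor in the exponent.

\subsubsection{The Tur\'an number of an arbitrary expansion}

Let $\chi(\h)$ be the least number of colors in a coloring of the center in which any two vertices of a common edge get different colors. It is at most the size of the center, and $\h$ is $k$-partite if and only if $\chi(\h)\le k$.

\begin{thm}\label{thm:main}
For any $h\ge2$ and $\delta\in(0,1)$ there exists $c>0$ such that the following holds. Let $\h$ be a $k$-uniform hypergraph with $h$ edges and kernel of size $t$. Suppose that $\chi(\h)\le(1-\delta)k$ and $n\ge(1+\delta)|V(\h)|$. Then
\[
\left(\frac{\delta k}{n}\right)^{t+1}\le\pi(n,\h)\le\left(\frac kn\right)^{c(t+1)} .
\]
\end{thm}

Since $n/k\ge1+\delta$, this gives $\log(1/\pi(n,\h))=\Theta_{h,\delta}\big((t+1)\log(n/k)\big)$. When $k$ is linear in $n$, the coloring hypothesis can be relaxed.

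\begin{thm}\label{thm:dense}
For any $h\ge2$ and $\delta\in(0,1)$ there exists $c>0$ such that the following holds. Let $\h$ be a $k$-uniform hypergraph with $h$ edges and kernel of size $t$. Suppose that each edge has at least $\delta k$ private vertices and that $n\ge(1+\delta)|V(\h)|$. Then $\pi(n,\h)\le e^{-c(t+1)}$.
\end{thm}

Let us explain why the hypotheses are needed.
\begin{itemize}
\item If $n=|V(\h)|$, then $\binom{[n-1]}{k}$ is $\h$-free and has density $1-k/n$, regardless of $t$.
\item If two edges $E,E'$ satisfy $|E\setminus E'|=d$, then a greedily chosen code gives $\pi(n,\h)\ge1/(n^{2d}+1)$, again regardless of $t$.
\item If $\chi(\h)>k$, then a complete $k$-partite hypergraph gives $\pi(n,\h)\ge k!/k^k$ for every $n$.
\end{itemize}
We do not determine the best constant $c$, and we obtain no exact values. For bounded centers the results of~\cite{FF,KL} are sharper. What is new is that $c$ does not depend on the center.

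\subsubsection{A Frankl--R\"odl theorem for arbitrary Venn diagrams}

The following case of Theorem~\ref{thm:dense} is the first one we prove, and the rest is built on it.

\begin{thm}\label{thm:linear}
For any $h\ge2$ and $\beta>0$ there exists $\epsilon>0$ such that the following holds. Let $\h$ be a $k$-uniform hypergraph with $h$ edges. Suppose that its kernel has size at least $\beta n$, that each edge has at least $\beta n$ private vertices, and that $|V(\h)|\le(1-\beta)n$. Then $\pi(n,\h)\le e^{-\epsilon n}$.
\end{thm}

Nothing is assumed about the other $2^h-h-2$ cells of the Venn diagram. If all of them are linear, this is the Frankl--R\"odl theorem. If all are empty, it is the Erd\H{o}s--Szemer\'edi conjecture with the size of the kernel prescribed. As far as we know, the theorem is new even for three sets that form a sunflower except for one point lying in exactly two of them.

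\subsubsection{Polynomial hitting in product spaces}

Let $\nu$ be a distribution on $\{0,1\}^h$ whose marginals all equal $\nu_1$. Let $(\mathbf A_1,\ldots,\mathbf A_h)$ be random subsets of $[n]$ in which the membership patterns of the $n$ points are independent samples from $\nu$. H\k{a}z{\l}a, Holenstein and Mossel~\cite{HHM} showed that, under a connectivity assumption on $\nu$, the probability that all the $\mathbf A_i$ fall in a family $\f$ is bounded below in terms of the measure of $\f$ alone. Their bound is triply exponentially small. We obtain a polynomial bound for a large class of distributions.

\begin{thm}\label{thm:hitting}
Suppose that $\nu$ has rational masses and equal marginals, and that its support contains $(0,\ldots,0)$, $(1,\ldots,1)$ and all unit vectors. Then there exists $C=C(\nu)$ such that for every $n$ and every $\f\subseteq\{0,1\}^n$,
\[
\Pr[\mathbf A_1,\ldots,\mathbf A_h\in\f]\ge\big(\nu_1^{\otimes n}(\f)/2\big)^{C}.
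\]
\end{thm}

\subsection{Techniques}

\subsubsection{Overview of previous techniques}

We use four known tools.
\begin{itemize}
\item The slice rank method~\cite{Tao,NS}, together with the modular polynomial of Frankl and Wilson~\cite{FW}, produces sunflowers with a controlled kernel.
\item The Frankl--R\"odl increment argument~\cite{FR} removes one point at a time, sometimes replacing a family by the union of its two slices. A related operation appears in~\cite{HHM}.
\item In the delta-system method~\cite{Fur}, one studies those subsets of a fixed edge that are kernels of sunflowers.
\item Hypercontractivity for global functions~\cite{KLLM1,KLM} shows that a family with no dense restriction expands under noise.
\end{itemize}

\subsubsection{Outline of our technique}

\textbf{Linear kernels.} We deform a sunflower into $\h$ in boundedly many steps, each of which has two parts. The first part turns a few kernel vertices into private ones, by finding a sunflower in the family of admissible kernels. The second part turns private or uncovered vertices into central vertices of any desired kind, in exactly the desired numbers. For the second part we run the Frankl--R\"odl argument with a different potential: the \emph{number of copies} of the current configuration replaces the densities of the families. With this potential the argument remains valid for several families even when cells are empty.

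\mn\textbf{Small kernels.} For a family of density $e^{-L}$ in a product space, we pass to the family of kernels of its sunflowers. This shrinks the dimension by a constant factor. By global hypercontractivity it also shrinks $L$ by a constant factor, after at most $L$ vertices have been put into the kernel of the copy. The total cost is a geometric series, as in the work of Alweiss, Lovett, Wu and Zhang~\cite{ALWZ}. We stop when the family is very dense or when the dimension is comparable to $t$.

\mn\textbf{Sparse ground sets.} Suppose that a family has density $(k/n)^{\ell}$. We show that some member has an $e^{-O(\ell)}$ fraction of its subsets of a suitable size as sunflower kernels, and that any configuration among these subsets lifts to the family. This reduces Theorem~\ref{thm:main} to Theorem~\ref{thm:dense}, applied \emph{inside a single edge}.

\subsection{Organization of the paper}

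Section~\ref{sec:prelim} fixes notation and quotes the two results that we use. Section~\ref{sec:sun} contains the algebraic input. Theorem~\ref{thm:linear} is proved in Section~\ref{sec:linear}. Section~\ref{sec:product} develops the reductions in product spaces, and Section~\ref{sec:proofs} completes the proofs of the other theorems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

The number $h\ge2$ is fixed throughout, and all constants may depend on it. Logarithms are natural. We write $\mu$ for the density of a family in its ambient space, which is either $\binom{[n]}{k}$ or $[D]^V$.

\mn\textbf{Types.} Let $A_1,\ldots,A_h$ be $k$-subsets of $[n]$. For $I\subseteq[h]$, the \emph{cell} $I$ consists of the points that lie in $A_i$ exactly when $i\in I$. The \emph{type} of the tuple is the vector $\vec a=(a_I)_{I\subseteq[h]}$ of cell sizes. The cell $\emptyset$ is the \emph{outer} cell, the cells $\{i\}$ are \emph{private}, and the cells with $|I|\ge2$ are \emph{central}. The cell $[h]$ is the kernel. The \emph{frame} of a tuple is obtained by deleting the kernel from each of its sets.

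The symmetric group acts transitively on the tuples of a given type. Let $\Lambda_{\vec a}(\f)$ be the fraction of tuples of type $\vec a$ that lie in $\f^h$, and let $\pi(\vec a)$ be the largest density of a family with $\Lambda_{\vec a}(\f)=0$. If $\vec a$ is the type of a copy of $\h$, then $\pi(\vec a)=\pi(n,\h)$. A union bound gives $\pi(\vec a)\le1-1/h$, and averaging shows that $\pi(n,\h)$ is non-increasing in $n$.

\mn\textbf{Profiles.} The \emph{profile} of a tuple is the vector $\vec p=(p_I)_{|I|\ge2}$ of the sizes of its central cells. We put $|\vec p\,|=\sum_Ip_I$ and denote the unit vectors by $\vec e_I$. A family \emph{realizes} $\vec p$ if some $h$-tuple of its members has profile $\vec p$. For given $n$ and $k$ the profile determines the type. So a $k$-uniform family contains $\h$ if and only if it realizes the profile of $\h$.

\mn\textbf{Packings.} A \emph{packing} is a possibly empty collection $\Pi$ of disjoint subsets of $[h]$, each of size at least two. Put $\vec e_\Pi=\sum_{I\in\Pi}\vec e_I$. Let $\chi(\vec p\,)$ be the minimum of $\sum_\Pi n_\Pi$ over all representations $\vec p=\sum_\Pi n_\Pi\vec e_\Pi$ with non-negative integers $n_\Pi$. Then $\chi(\vec p\,)\le|\vec p\,|$, and $\chi(\vec p\,)=\chi(\h)$ for the profile of $\h$.

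\subsection{Product spaces}

We identify $y\in[D]^V$ with the set $\{(v,y_v):v\in V\}$. Words $w^1,\ldots,w^h\in[D]^P$ are \emph{disjoint} if their entries are pairwise distinct in every coordinate.

\begin{obs}\label{obs}
Let $\A\subseteq[D]^V$.
\begin{enumerate}
\item Any $j$ coordinates can be fixed so that the resulting restriction $\A'$ has $\mu(\A')\ge\mu(\A)$. If any restriction of $j$ coordinates realizes $\vec p-j\vec e_{[h]}$, then $\A$ realizes $\vec p$.
\item Let $P\subseteq V$, let $w^1,\ldots,w^h\in[D]^P$ be disjoint, and let $\Pi$ be a packing. If the family $\{z\in[D]^{V\setminus P}:(z,w^i)\in\A\text{ for all }i\}$ realizes $\vec p-|P|\vec e_\Pi$, then $\A$ realizes $\vec p$.
\end{enumerate}
\end{obs}

Part (1) is immediate. For (2), complete the $i$th member of the tuple by $w^{\min I}$ if $i\in I\in\Pi$, and by $w^i$ if $i$ lies in no part of $\Pi$.

\subsection{Slice rank and hypercontractivity}

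A \emph{slice} is a function on $X^r$ of the form $g(x_i)\,g'(x_1,\ldots,x_{i-1},x_{i+1},\ldots,x_r)$.

\begin{lem}[Tao~\cite{Tao}; see {\cite[Lemma 4.7]{BCC}}]\label{lem:slice}
Let $r\ge2$ and let $X$ be finite. Over any field, the indicator of the diagonal of $X^r$ is not a sum of fewer than $|X|$ slices.
\end{lem}

For $f\colon[D]^V\to\mathbb R$, let $f=\sum_Tf^{=T}$ be the Efron--Stein decomposition with respect to the uniform measure, and let $\mathrm T_\rho f=\sum_T\rho^{|T|}f^{=T}$. We write $f_{S\to y}$ for the restriction that fixes the coordinates in $S$ to $y$.

\begin{thm}[Keller, Lifshitz and Marcus~\cite{KLM}]\label{thm:KLM}
There is an absolute constant $\rho_0\in(0,1)$ such that the following holds for all $D$ and $V$. If $\|f_{S\to y}\|_2\le2^{|S|}\|f\|_2$ for all $S\subseteq V$ and $y\in[D]^S$, then $\|\mathrm T_{\rho_0}f\|_4\le\|f\|_2$.
\end{thm}

\section{Sunflowers with a Prescribed Kernel}\label{sec:sun}

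\subsection{The algebraic bound}

An \emph{$(r,q)$-sunflower} in $[D]^m$ is a sequence of $r$ points whose entries are pairwise distinct in $q$ coordinates and all equal in the other $m-q$ coordinates.

If $q$ is not prescribed, the next bound is a product-space form of the Erd\H{o}s--Szemer\'edi conjecture (see~\cite{ASU}). Qualitatively, that case is due to~\cite{NS} for $r=3$ and to~\cite{BHL} in general. We need control over $q$, so we give a proof.

\begin{prop}\label{prop:alg}
Let $r\ge2$, let $q$ be a prime, let $1\le s<q$, and put $m=q+s$. If $\A\subseteq[D]^m$ contains no $(r,q)$-sunflower, then $\mu(\A)\le(2r^2)^mD^{-s/r}$.
\end{prop}

\begin{proof}
Regard $[D]$ as a subset of a field of characteristic $q$. Let $E(u_1,\ldots,u_r)$ be a polynomial that agrees on $[D]^r$ with the indicator of $u_1=\cdots=u_r$. Divide $E$ by $\prod_{i<j}(u_i-u_j)$, whose lexicographically leading monomial is $u_1^{r-1}u_2^{r-2}\cdots u_{r-1}$, and let $T$ be the remainder. No monomial of $T$ is divisible by that leading monomial. Hence
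\begin{equation}\label{eq:T}
T=\sum_{i=1}^{r-1}\sum_{e=0}^{r-2}u_i^e\,T_{i,e},\qquad\text{where $T_{i,e}$ does not involve $u_i$.}
\end{equation}
Moreover, $N:=T-E$ vanishes unless $u_1,\ldots,u_r$ are pairwise distinct.

For $y^1,\ldots,y^r\in[D]^m$, let $E_v,T_v,N_v$ be the values of $E,T,N$ at $(y^1_v,\ldots,y^r_v)$. Put
\[
\sigma_j=\sum_{|J|=j}\prod_{v\in J}N_v\prod_{v\notin J}E_v,\qquad
\tau_l=\sum_{|J|=l}\prod_{v\in J}N_v\prod_{v\notin J}T_v,\qquad
\Psi=\sum_{l=0}^{q-1}(-1)^l\tau_l .
\]
Since $T=E+N$, we have $\tau_l=\sum_j\binom jl\sigma_j$. So the coefficient of $\sigma_0$ in $\Psi$ is $1$, and for $j\ge1$ the coefficient of $\sigma_j$ is $(-1)^{q-1}\binom{j-1}{q-1}$. By Lucas's theorem, the latter vanishes for all $1\le j<2q$ except $j=q$. Thus $\Psi=\sigma_0\pm\sigma_q$. On $\A^r$ we have $\sigma_q=0$ by assumption, so there $\Psi$ is the indicator of the diagonal.

On the other hand, $\Psi$ is a signed sum of at most $2^m$ products, each containing at least $s$ factors $T_v$. Expanding $s$ of these factors by~\eqref{eq:T} gives at most $r^{2s}$ terms per product. In each term some index $i$ was chosen in a set $J'$ of at least $s/r$ coordinates. The term is then a monomial in $y^i$ times a function that depends on $y^i$ only through the coordinates outside $J'$. Splitting according to the values of those coordinates writes it as a sum of at most $D^{m-s/r}$ slices. Lemma~\ref{lem:slice} gives $|\A|\le2^mr^{2s}D^{m-s/r}$.
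\end{proof}

\subsection{A member is the base of many sunflowers}

From now on $r=h+1$. We transfer Proposition~\ref{prop:alg} to arbitrary dimension by grouping coordinates into blocks. The loss will depend only on the density of the family.

\begin{defn}
A \emph{$w$-palette} $W$ on $V$ assigns to each $v\in V$ disjoint $w$-subsets $W^0_v,\ldots,W^h_v$ of $[D]$. Given $\A\subseteq[D]^V$ and $P\subseteq V$, a point $z\in[D]^{V\setminus P}$ is \emph{$(P,W)$-extendable} if for each $i\in[h]$ some $y\in\A$ satisfies $y|_{V\setminus P}=z$ and $y_v\in W_v^i$ for all $v\in P$.
\end{defn}

\begin{prop}\label{prop:sample}
For any $\rho\in(0,1)$ there exist $C,D_0$ such that the following holds. Let $D\ge D_0$, $1\le w\le D/r$ and $\ell\ge1$. Let $\A\subseteq[D]^V$ satisfy $\mu(\A)\ge D^{-\ell}$, and let $0\le u\le(1-\rho)|V|$. Then there is an integer $u'\ge0$ with $u-C\ell\le u'\le u$ for which
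\[
\Pr\big[\mathbf x\in\A\text{ and }\mathbf x|_{V\setminus\mathbf P}\text{ is $(\mathbf P,\mathbf W)$-extendable}\big]\ge\mu(\A)\left(\frac{w}{2D}\right)^{C\ell}.
\]
Here $\mathbf W$ is a uniform $w$-palette, $\mathbf x$ is uniform in $\prod_v\mathbf W^0_v$, and $\mathbf P$ is an independent uniform $u'$-subset of $V$.
\end{prop}

\begin{proof}
Let $s=\lceil3r\ell\rceil$, choose a prime $q\in[s/\rho,2s/\rho]$, and put $m=q+s=O_\rho(\ell)$. If $D_0$ is large in terms of $\rho$, then
\[
(2r^2)^mD^{-s/r}\le D^{-2s/(3r)}\le D^{-2\ell}\le\mu(\A)/2 .
\]
Put $b=\lfloor u/q\rfloor$ and $u'=bq$. If $b=0$ the assertion is trivial, so assume $b\ge1$. Note that $bm\le(1+\rho)u\le|V|$.

Choose uniformly random disjoint $b$-sets $B_1,\ldots,B_m\subseteq V$, and independent uniform permutations $\sigma_v$ of $[D]$ for $v\in V$. Define $\phi\colon[D]^m\to[D]^V$ by $\phi(y)_v=\sigma_v(y_j)$ for $v\in B_j$, and $\phi(y)_v=\sigma_v(1)$ outside the blocks. Each $\phi(y)$ is uniform, so $\phi^{-1}(\A)$ has expected density $\mu(\A)$.

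Call $y$ \emph{rooted} if it is the first member of an $(r,q)$-sunflower in $\phi^{-1}(\A)$. The non-rooted points of $\phi^{-1}(\A)$ contain no such sunflower, so by Proposition~\ref{prop:alg} their density is at most $\mu(\A)/2$. By symmetry, $y^0=(1,\ldots,1)$ is rooted with probability at least $\mu(\A)/2$. Hence there is a fixed $q$-set $J\subseteq[m]$ such that, with probability at least $2^{-m-1}\mu(\A)$, the set $\phi^{-1}(\A)$ contains a sunflower $y^0,y^1,\ldots,y^h$ whose non-constant coordinates are exactly $J$.

Fix disjoint $w$-sets $Q_0,\ldots,Q_h\subseteq[D]$ with $1\in Q_0$. For each $j$, relabel the symbols of the $j$th coordinate of $[D]^m$ by an independent uniform permutation that fixes $1$. This does not change the law of $\phi$. For a given sunflower as above, the relabeled points satisfy $y^i_j\in Q_i$ for all $i\in[h]$ and $j\in J$ with probability at least $(w/D)^{hq}$.

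Finally, let $\mathbf W_v^i=\sigma_v(Q_i)$, $\mathbf x=\phi(y^0)$ and $\mathbf P=\bigcup_{j\in J}B_j$. These have the required joint law. The event in the statement has probability at least $2^{-m-1}(w/D)^{hq}\mu(\A)\ge(w/2D)^{hm}\mu(\A)$.
\end{proof}

\section{Dense Families Contain Any Hypergraph with a Linear Kernel}\label{sec:linear}

\subsection{Proof overview}

We prove Theorem~\ref{thm:linear} using three operations on types. Blowing up turns the existence of one copy into a count of copies. Shrinking moves vertices from the kernel to the private cells. Adding creates central vertices in exact numbers. Together they allow a step of fixed length in the space of types, and boundedly many such steps lead from a sunflower to the desired type.

\subsection{Blowing up a type and shrinking the kernel}

Given $n,k,b$, put
\begin{equation}\label{eq:scale}
k'=\lfloor k/b\rfloor,\qquad m=k'+\lfloor(n-k)/b\rfloor .
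\end{equation}
Let $\vec a'$ be a type of $k'$-subsets of $[m]$. Its \emph{blow-up} $\hat a$ is the type of $k$-subsets of $[n]$ obtained from $b\vec a'$ by adding $k-bk'$ points to the kernel and the remaining points to the outer cell. Both additions are smaller than $b$.

\begin{lem}\label{lem:blow}
Every $\f\subseteq\binom{[n]}k$ satisfies $\Lambda_{\hat a}(\f)\ge2^{-hm}\big(\mu(\f)-\pi(\vec a')\big)$.
\end{lem}

\begin{proof}
Choose uniformly random disjoint sets $B_0,B_1,\ldots,B_m\subseteq[n]$, where $|B_0|=k-bk'$ and the others have size $b$. For $Y\in\binom{[m]}{k'}$ let $\phi(Y)=B_0\cup\bigcup_{j\in Y}B_j$. The family $\phi^{-1}(\f)$ has expected density $\mu(\f)$. So it contains a tuple of type $\vec a'$ with probability at least $\mu(\f)-\pi(\vec a')$. There are at most $2^{hm}$ such tuples, and $\phi$ maps each of them to a uniform tuple of type $\hat a$.
\end{proof}

\begin{lem}\label{lem:shrink}
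There exist constants $C_1$ and $D_1\ge h$ such that the following holds. Let $q$ be a prime, and let $\vec a$ be a type with $a_{[h]}\ge2q$ and $a_\emptyset\ge2D_1q$. Obtain $\vec a^*$ from $\vec a$ by subtracting $q$ from the kernel, adding $q$ to each private cell, and subtracting $(h-1)q$ from the outer cell. If $\Lambda_{\vec a}(\f)\ge e^{-q}$, then $\Lambda_{\vec a^*}(\f)\ge e^{-C_1q}$.
\end{lem}

\begin{proof}
Let $m=2q-1$. Choose $D_1$ so that, for every prime $q$, Proposition~\ref{prop:alg} bounds the density of an $(h,q)$-sunflower-free subset of $[D_1]^m$ by $e^{-2q}$.

Choose a uniform frame of type $\vec a$. Outside it, choose uniformly a set $K_0$ of size $a_{[h]}-m$ and $m$ ordered $D_1$-sets, all disjoint. Each $y\in[D_1]^m$ selects one point from each of the $m$ sets. Taking these points and $K_0$ as the kernel gives a uniform tuple $\theta(y)$ of type $\vec a$.

The set $\{y:\theta(y)\in\f^h\}$ has expected density at least $e^{-q}$. So it contains an $(h,q)$-sunflower with probability at least $e^{-q}-e^{-2q}\ge e^{-2q}$. For a fixed sunflower $y^1,\ldots,y^h$, taking the $i$th set from $\theta(y^i)$ for each $i$ gives a uniform tuple of type $\vec a^*$. There are at most $D_1^{2hq}$ sunflowers, so $\Lambda_{\vec a^*}(\f)\ge e^{-2q}D_1^{-2hq}$.
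\end{proof}

\subsection{Adding central vertices}

\begin{prop}\label{prop:add}
For any $\beta>0$ there exists $\gamma>0$ such that the following holds for all large $n$. Let $\vec a$ be a type whose outer and private cells have size at least $\beta n$, and let $\vec p_0$ be its profile. If $\Lambda_{\vec a}(\f)\ge e^{-\gamma n}$, then $\f$ realizes $\vec p_0+\vec d_0$ for every non-negative integer vector $\vec d_0$ with $|\vec d_0|\le\gamma n$.
\end{prop}

\begin{proof}
Put $\zeta=\beta^2/(6h)$ and $\gamma=\beta\zeta/8$. For $|I|\le1$ let $\nu(I)=a_I/(n-|\vec p_0|)\ge\beta$. For $N\ge|\vec p\,|$, let $\PP_{N,\vec p}$ be the following distribution on $h$-tuples of subsets of $[N]$. The central cells are chosen uniformly with sizes $\vec p$. Every other point is placed independently in a cell $I$ with $|I|\le1$, according to $\nu$.

We run a process whose state consists of $N$, two profiles $\vec p$ and $\vec d$, and families $\f_1,\ldots,\f_h$ of subsets of $[N]$. It maintains the following property.
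\begin{quote}
$(*)$ Every tuple in $\f_1\times\cdots\times\f_h$ with profile $\vec p+\vec d$ extends, by points of $[n]\setminus[N]$, to a tuple in $\f^h$ with profile $\vec p_0+\vec d_0$.
\end{quote}
The \emph{potential} of the state is $\Lambda=\PP_{N,\vec p}(\f_1\times\cdots\times\f_h)$.

We start with $N=n$, $\vec p=\vec p_0$, $\vec d=\vec d_0$ and $\f_i=\f$. Under $\PP_{n,\vec p_0}$ the most likely type is $\vec a$, so it has probability at least $(n+1)^{-h-1}$. Conditioned on this type, the tuple is uniform. Hence initially $\Lambda\ge e^{-2\gamma n}$.

Suppose that $\vec d\ne0$ and $N-|\vec p\,|\ge\beta n$. Let $\f_i^0$ and $\f_i^1$ be the families of subsets $A\subseteq[N-1]$ with $A\in\f_i$ and with $A\cup\{N\}\in\f_i$, respectively. For $I\subseteq[h]$ let $E_I$ be the product over $i$ of $\f_i^1$ for $i\in I$ and $\f_i^0$ for $i\notin I$. Conditioning on the cell of the point $N$ gives $\Lambda=\sum_Iw_I\Lambda_I$, where the $w_I$ sum to $1$ and
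\begin{align*}
w_I&=p_I/N,&\Lambda_I&=\PP_{N-1,\vec p-\vec e_I}(E_I)&&\text{for }|I|\ge2,\\
w_I&=\nu(I)(N-|\vec p\,|)/N\ge\beta^2,&\Lambda_I&=\PP_{N-1,\vec p}(E_I)&&\text{for }|I|\le1.
\end{align*}
Terms with $w_I=0$ are omitted. Write $\PP=\PP_{N-1,\vec p}$. We decrease $N$ by one, using the first case that applies.

\mn\textbf{Case 1: $\Lambda_I\ge(1+\zeta)\Lambda$ for some $I$.} Replace the families by the factors of $E_I$. If $I$ is central, subtract $\vec e_I$ from $\vec p$. Property $(*)$ is preserved, since the point $N$ can be put in the cell $I$.

\mn\textbf{Case 2: $\PP(E_\emptyset\cup E_{\{i\}})\ge(1+\zeta)\Lambda$ for some $i$.} This union is a product, with $i$th factor $\f_i^0\cup\f_i^1$ and other factors $\f_j^0$. Replace the families by these factors. Property $(*)$ is preserved, since the point $N$ will be added to at most one set.

\mn\textbf{Case 3: neither holds.} For $|I|\le1$ we have $\Lambda\le w_I\Lambda_I+(1-w_I)(1+\zeta)\Lambda$, and so $\PP(E_I)\ge(1-\zeta/\beta^2)\Lambda$. As Case 2 fails,
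\[
\PP(E_\emptyset\setminus E_{\{i\}})\le(\zeta+\zeta/\beta^2)\Lambda\le\frac{\Lambda}{3h}\qquad\text{for every }i .
\]
Therefore the event $G=E_\emptyset\cap E_{\{1\}}\cap\cdots\cap E_{\{h\}}$ satisfies $\PP(G)\ge(1-\frac1{6h}-\frac13)\Lambda\ge\Lambda/2$. On $G$ the $i$th set lies in $\f_i^0\cap\f_i^1$ for every $i$. Hence $G\subseteq E_I$ for \emph{every} $I$. Pick $I$ with $d_I>0$, replace the families by the factors of $E_I$, subtract $\vec e_I$ from $\vec d$, and keep $\vec p$. Property $(*)$ is preserved, and the potential is at least $\Lambda/2$.

\medskip
Case 3 occurs at most $\gamma n$ times. The potential never exceeds $1$, so the number $g$ of other steps satisfies $(1+\zeta)^g\le e^{2\gamma n}2^{\gamma n}$. Thus there are at most $7\gamma n/\zeta<\beta n$ steps in total. The quantity $N-|\vec p\,|$ starts at $(h+1)\beta n$ or more and drops by at most one per step, so it stays above $\beta n$. The process therefore ends with $\vec d=0$ and $\Lambda>0$, and $(*)$ gives the assertion.
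\end{proof}

\subsection{Proof of Theorem~\ref{thm:linear}}

Call a type on $n$ points \emph{$\beta$-wide} if its outer cell, its private cells and its kernel all have size at least $\beta n$.

\begin{prop}\label{prop:step}
For any $\beta>0$ there exist $\eta>0$ and $b\in\mathbb N$ such that the following holds for all large $n$. Let $\vec a$ be a $\beta$-wide type of $k$-subsets of $[n]$. With $k',m$ as in~\eqref{eq:scale}, let $\vec a'$ be a type of $k'$-subsets of $[m]$ such that
\[
|ba'_I-a_I|\le\eta n\ \text{ for all }I,\qquad ba'_I\le a_I\ \text{ for }2\le|I|<h .
\]
Then $\pi(\vec a)\le\pi(\vec a')+e^{-m}$.
\end{prop}

\begin{proof}
Let $\gamma$ be given by Proposition~\ref{prop:add} for $\beta/2$. Take $\eta$ small in terms of $\beta$ and $\gamma$, and let $b=\lceil(h+1)/\eta\rceil$. Suppose that $\mu(\f)>\pi(\vec a')+e^{-m}$. By Lemma~\ref{lem:blow},
\[
\Lambda_{\hat a}(\f)\ge e^{-(h+1)m}\ge e^{-\eta n},
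\]
and each cell of $\hat a$ is within $2\eta n$ of the corresponding cell of $\vec a$.

Apply Lemma~\ref{lem:shrink} to $\hat a$ with a prime $q\in[2\eta n,4\eta n]$. The resulting type $\vec a^*$ satisfies $\Lambda_{\vec a^*}(\f)\ge e^{-4C_1\eta n}\ge e^{-\gamma n}$. Its outer and private cells have size at least $\beta n/2$. Each of its central cells, including the kernel, is at most the corresponding cell of $\vec a$, and the total difference is $O(\eta n)\le\gamma n$. By Proposition~\ref{prop:add}, $\f$ realizes the profile of $\vec a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $\vec a$ be a $\beta$-wide type of $k$-subsets of $[n]$. Since $\pi(\vec a)\le1-1/h$, we may assume that $n$ is large. Put $\beta'=\beta/(10D_1)$, let $\eta,b$ be given by Proposition~\ref{prop:step} for $\beta'/2$, and let $J=\lceil2/\eta\rceil$. Choose a prime $q$ with $\beta'n\le b^Jq\le2\beta'n$. Let $\vec s$ be the type of a sunflower of $k$-subsets of $[n]$ with petals of size $b^Jq$. Both $\vec a$ and $\vec s$ are $\beta'$-wide.

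For $0\le j\le J$ put
\[
k_j=\lfloor k/b^j\rfloor,\qquad n_j=k_j+\lfloor(n-k)/b^j\rfloor,\qquad
\vec x^{\,j}=b^{-j}\Big(\big(1-\tfrac jJ\big)\vec a+\tfrac jJ\,\vec s\Big).
\]
Let $\vec a^{\,j}$ be the type of $k_j$-subsets of $[n_j]$ whose central cells are $\lfloor x^j_I\rfloor$. Its other cells are then $x_I^j+O(1)$, so it exists and is $(\beta'/2)$-wide.

The pair $(k_{j+1},n_{j+1})$ arises from $(k_j,n_j)$ by~\eqref{eq:scale}. For all $I$,
\[
|ba^{j+1}_I-a^j_I|\le\frac{n}{Jb^j}+O(b)\le\eta n_j .
\]
For $2\le|I|<h$ we have $s_I=0$, so $bx_I^{j+1}\le x_I^j$ and hence $ba_I^{j+1}\le a^j_I$. Proposition~\ref{prop:step} thus gives $\pi(\vec a^{\,j})\le\pi(\vec a^{\,j+1})+e^{-n_{j+1}}$.

Now $\vec a^{\,0}=\vec a$, while $\vec a^{\,J}$ is a sunflower with petals of size $q$. Apply Lemma~\ref{lem:shrink} to the type of $h$ equal $k_J$-subsets of $[n_J]$, for which $\Lambda$ is just the density. This gives $\pi(\vec a^{\,J})\le e^{-q}$. Altogether,
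\[
\pi(\vec a)\le e^{-q}+\sum_{j=1}^Je^{-n_j}\le e^{-\epsilon n}.\qedhere
\]
\end{proof}

\section{Reductions in Product Spaces}\label{sec:product}

In this section we prove four lemmas about families in $[D]^V$ and combine them to handle small kernels. Throughout, $D$ is a multiple of $r=h+1$. In each lemma $D$ is assumed to be large in terms of $h$ (and $\delta$, where it appears), and the constants do not depend on $D$.

\subsection{Very dense families}

The first lemma is a version of Erd\H{o}s's argument for complete partite hypergraphs~\cite{Erd}.

\begin{lem}\label{lem:box}
There exists $c_0\in(0,1)$ such that every $\A\subseteq[D]^V$ with $\mu(\A)\ge D^{-c_0}$ realizes every profile $\vec p$ with $\chi(\vec p\,)\le|V|$.
\end{lem}

\begin{proof}
Suppose that $\A$ has density $\mu\ge2h/D$, and let $P\subseteq V$. Choose independent uniform permutations $\sigma_v$ of $[D]$, let $w^j=(\sigma_v(j))_{v\in P}$, and let $z\in[D]^{V\setminus P}$ be uniform. The number $N$ of $j\in[D]$ with $(z,w^j)\in\A$ has mean $\mu D$. By symmetry and convexity,
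\[
\Pr\big[(z,w^j)\in\A\text{ for all }j\le h\big]=\frac{\E\binom Nh}{\binom Dh}\ge\frac{\E\max(N-h,0)^h}{D^h}\ge\Big(\frac\mu2\Big)^h .
\]
So for some disjoint words, the family in Observation~\ref{obs}(2) has density at least $(\mu/2)^h$.

Write $\vec p=\sum_\Pi n_\Pi\vec e_\Pi$ with $\sum_\Pi n_\Pi=|V|$, padding with the empty packing. Apply the above step once for each of the $B$ packings, with $|P|=n_\Pi$. The density stays above $(\mu(\A)/4)^{h^B}$, which exceeds $2h/D$ if $c_0=1/(2h^B)$. At the end no coordinates remain and the family is non-empty, so it realizes the zero profile.
\end{proof}

\subsection{Trimming the center}

\begin{lem}\label{lem:trim}
For any $\delta\in(0,1)$ there exists $C_2\ge1$ such that the following holds. Let $\ell\ge1$, let $\A\subseteq[D]^V$ satisfy $\mu(\A)\ge D^{-\ell}$, and let $\chi(\vec p\,)\le(1-\delta)|V|$. Then there are a family $\A'\subseteq[D]^{V'}$ and a profile $\vec p\,'$ with
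\[
\mu(\A')\ge D^{-C_2\ell},\qquad|V'|\ge\delta|V|+p_{[h]},\qquad p'_{[h]}=p_{[h]},\qquad\sum_{I\ne[h]}p'_I\le C_2\ell,
\]
such that $\A$ realizes $\vec p$ whenever $\A'$ realizes $\vec p\,'$.
\end{lem}

\begin{proof}
Write $\vec p=\sum_\Pi n_\Pi\vec e_\Pi$ with $\sum_\Pi n_\Pi\le(1-\delta)|V|$. We treat the non-empty packings $\Pi\ne\{[h]\}$ one at a time, removing at most $n_\Pi$ coordinates for each.

When $\Pi$ is treated, the current coordinate set $V_1$ has $|V_1|\ge\delta|V|+n_\Pi$, so $n_\Pi\le(1-\delta)|V_1|$. Apply Proposition~\ref{prop:sample} with $\rho=\delta$, $w=1$ and $u=n_\Pi$. It gives a set $P$ with $n_\Pi-O_\delta(\ell)\le|P|\le n_\Pi$, and a $1$-palette for which the extendable points have density at least $D^{-O_\delta(\ell)}$. A $1$-palette defines $h$ disjoint words on $P$. So by Observation~\ref{obs}(2) we may pass to the extendable points and subtract $|P|\vec e_\Pi$ from the profile.

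Each step multiplies $\ell$ by a constant and leaves $O_\delta(\ell)$ copies of $\vec e_\Pi$ in the profile. There are boundedly many steps.
\end{proof}

\subsection{Moving the problem inside one edge}

\begin{lem}\label{lem:inside}
There exists $C_3$ such that the following holds. Let $\ell\ge1$ and $|V|\ge C_3\ell$. Let $\A\subseteq[D]^V$ satisfy $\mu(\A)\ge D^{-\ell}$, and let $|\vec p\,|\le|V|/(8h)$. Then there is a type $\vec a$ of subsets of $V$, with profile $\vec p$ and with outer and private cells of size at least $|V|/(8h)$, such that $\A$ realizes $\vec p$ whenever $\pi(\vec a)<e^{-C_3\ell}$.
\end{lem}

\begin{proof}
Apply Proposition~\ref{prop:sample} with $\rho=1/(4h)$, $w=D/r$ and $u=(1-\rho)|V|$, and put $k'=|V|-u'$. If $C_3$ is large, then $|V|/(4h)\le k'\le|V|/(2h)$. So the type $\vec a$ of $k'$-subsets of $V$ with profile $\vec p$ exists, and its cells are as required.

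Since $\Pr[\mathbf x\in\A]=\mu(\A)$, we can fix $\mathbf W=W$ and $\mathbf x=x\in\A$ so that the family
\[
\s=\Big\{S\in\binom V{k'}:x|_S\text{ is $(V\setminus S,W)$-extendable}\Big\}
\]
has density at least $(2r)^{-C\ell}\ge e^{-C_3\ell}$. If $\pi(\vec a)<e^{-C_3\ell}$, then some $S_1,\ldots,S_h\in\s$ have profile $\vec p$.

Choose $y^i\in\A$ that agrees with $x$ on $S_i$ and has $y^i_v\in W^i_v$ for $v\notin S_i$. As $x_v\in W^0_v$, for $i\ne j$ we have $y^i_v=y^j_v$ if and only if $v\in S_i\cap S_j$. Hence $y^1,\ldots,y^h$ have profile $\vec p$.
\end{proof}

\subsection{The family of kernels is denser}

Fix $\rho=\rho_0/3$, with $\rho_0$ as in Theorem~\ref{thm:KLM}.

\begin{lem}\label{lem:gain}
Let $L\ge c_0\log D$ and $|V|\ge2L/\rho$, and let $\A\subseteq[D]^V$ satisfy $\mu(\A)\ge e^{-L}$. Then there are an integer $0\le j\le L$ and a family $\K\subseteq[D]^{V'}$ with
\[
|V'|\ge\rho|V|/2,\qquad\mu(\K)\ge e^{-7L/8},
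\]
such that $\A$ realizes $\vec p$ whenever $\K$ realizes $\vec p-j\vec e_{[h]}$.
\end{lem}

\begin{proof}
Choose a restriction $\A_1=\A_{S\to y}$ that maximizes $4^{-|S|}\mu(\A_{S\to y})$. Put $j=|S|$, $V_1=V\setminus S$, $\mu_1=\mu(\A_1)$, and let $f$ be the indicator of $\A_1$. Then $j\le L$ and $\mu_1\ge e^{-L}$, and by maximality $f$ satisfies the hypothesis of Theorem~\ref{thm:KLM}. H\"older's inequality gives
\begin{equation}\label{eq:sse}
\langle f,\mathrm T_{\rho_0}f\rangle\le\|f\|_{4/3}\,\|\mathrm T_{\rho_0}f\|_4\le\mu_1^{5/4}.
\end{equation}

Apply Proposition~\ref{prop:sample} to $\A_1$ with $\ell=L/(c_0\log D)$, $w=D/r$ and $u=(1-\rho)|V_1|$. As $D$ is large, we have $2C\ell\log(2r)\le L/8$, and in particular $C\ell\le L\le\rho|V_1|$. So $\mathbf V'=V_1\setminus\mathbf P$ has size between $\rho|V_1|\ge\rho|V|/2$ and $2\rho|V_1|$.

Given $\mathbf P$ and the palette on $\mathbf P$, let $\K\subseteq[D]^{\mathbf V'}$ be the family of extendable points. Let $g(z)$ be the average of $f(z,\cdot)$ over $\prod_{v\in\mathbf P}\mathbf W^0_v$. Proposition~\ref{prop:sample} says that
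\begin{equation}\label{eq:corr}
\E\,\langle g,1_\K\rangle\ge\mu_1(2r)^{-C\ell}.
\end{equation}

We have $\E\|g\|_2^2=\E f(\mathbf x)f(\mathbf x')$, where $\mathbf x,\mathbf x'$ agree on $\mathbf V'$, and for $v\in\mathbf P$ the entries $\mathbf x_v,\mathbf x'_v$ are independent samples from the same random set $\mathbf W^0_v$. These two entries coincide with probability $r/D$. So $\mathbf x'_v$ is a noisy copy of $\mathbf x_v$ with correlation $\lambda=(r-1)/(D-1)\le\rho$. Therefore
\[
\E\|g\|_2^2=\sum_T\E\big[\lambda^{|T\cap\mathbf P|}\big]\,\|f^{=T}\|_2^2 .
\]
Every set $T'$ is contained in $\mathbf V'$ with probability at most $(2\rho)^{|T'|}$. Hence
\[
\E\big[\lambda^{|T\cap\mathbf P|}\big]\le\E\prod_{v\in T}(\lambda+1_{v\in\mathbf V'})\le(\lambda+2\rho)^{|T|}\le\rho_0^{|T|},
\]
and~\eqref{eq:sse} yields $\E\|g\|_2^2\le\mu_1^{5/4}$. By~\eqref{eq:corr} and Cauchy--Schwarz,
\[
\E\,\mu(\K)\ge\mu_1^{3/4}(2r)^{-2C\ell}\ge e^{-7L/8}.
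\]
Fix an outcome for which $\mu(\K)$ is at least this large.

Given $z^1,\ldots,z^h\in\K$, extend $z^i$ to a member of $\A_1$ whose entries on $P$ lie in the sets $W^i_v$. This creates no central vertices. Observation~\ref{obs}(1) completes the proof.
\end{proof}

\subsection{Small kernels over a fixed alphabet}

\begin{prop}\label{prop:partite}
There exist $D\ge h$ and $\epsilon_1\in(0,1)$ such that the following holds. Let $\vec p$ be a profile with $t=p_{[h]}\ge1/\epsilon_1$ and $|\vec p\,|\le|V|/(32h)$. Then every $\A\subseteq[D]^V$ with $\mu(\A)\ge e^{-\epsilon_1t}$ realizes $\vec p$.
\end{prop}

\begin{proof}
Fix $D$ for which the four lemmas above hold, with $\delta=1/2$ in Lemma~\ref{lem:trim}. Then take $\epsilon_1$ sufficiently small, and put $M=32h/\rho$.

Apply Lemma~\ref{lem:trim} with $\ell=\epsilon_1t$. We obtain a family of dimension at least $16ht$ and density at least $e^{-L_0}$, where $L_0=C_2\epsilon_1t\log D\le t/16$. The new profile has kernel $t$, and its other entries sum to at most $t$.

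Put $L_i=(7/8)^iL_0$. As long as the dimension exceeds $Mt$ and $L_i\ge c_0\log D$, apply Lemma~\ref{lem:gain} with $L=L_i$. The dimension never drops below $\rho Mt/2=16ht$. The kernel of the profile decreases in total by at most $\sum_iL_i\le8L_0\le t/2$. So when the process stops, it remains to show that a family $\A''\subseteq[D]^{V''}$ realizes a profile $\vec p\,''$, where
\[
p''_{[h]}\ge t/2,\qquad|\vec p\,''|\le2t\le|V''|/(8h).
\]

If the process stopped because $L_i<c_0\log D$, this follows from Lemma~\ref{lem:box}. Otherwise $|V''|\le Mt$. Apply Lemma~\ref{lem:inside} with $\ell=C_2\epsilon_1t$. The type $\vec a$ that it provides is $\beta$-wide for $\beta=1/(2M)$. By Theorem~\ref{thm:linear}, $\pi(\vec a)\le e^{-\epsilon|V''|}\le e^{-\epsilon t}$, where $\epsilon$ depends only on $h$. This is less than $e^{-C_3\ell}$ when $\epsilon_1$ is small.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:proofs}

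\subsection{Proof of Theorem~\ref{thm:dense}}

By monotonicity we may assume that $n=\lceil(1+\delta)|V(\h)|\rceil\le2hk$. The outer and private cells of the type $\vec a$ of $\h$ then have size at least $\beta n$, where $\beta=\delta/(2h)$. Let $D,\epsilon_1$ be as in Proposition~\ref{prop:partite}, and put $\alpha=\beta/(10D)$.

If $t\ge\alpha n/(200h)$, the assertion follows from Theorem~\ref{thm:linear}. If $t$ is bounded in terms of $h$ and $\delta$, it follows from $\pi(\vec a)\le1-1/h$. So assume that $t$ is large and $t\le\alpha n/(200h)$. We first build most of the center of $\h$ around a temporary kernel of size about $\alpha n$.

Let $b=\lceil4hn/(\epsilon_1t)\rceil$ and define $k',m$ by~\eqref{eq:scale}. Then
\[
\frac{\epsilon_1t}{10h}\le m\le\frac{\epsilon_1t}{4h}.
\]
Let $\vec a'$ be the type of $k'$-subsets of $[m]$ with $a'_{[h]}=\lfloor\alpha m\rfloor$ and $a'_I=\lfloor a_I/b\rfloor$ for $2\le|I|<h$. Its private cells have size at least $\beta m-\alpha m-1$. For the outer cell we use the identity $a_\emptyset=n-hk+\sum_{|I|\ge2}(|I|-1)a_I$ and its analogue for $\vec a'$. Since $t/b\le\alpha m$, they give
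\[
a'_\emptyset\ge a_\emptyset/b-O(1)\ge\beta m/2 .
\]
So $\vec a'$ exists and is $(\alpha/2)$-wide. Theorem~\ref{thm:linear} gives $\pi(\vec a')\le e^{-\epsilon m}$ for some $\epsilon=\epsilon(h,\delta)\le1$.

Let $\f\subseteq\binom{[n]}k$ satisfy $\mu(\f)\ge2e^{-\epsilon m}$. By Lemma~\ref{lem:blow},
\[
\Lambda_{\hat a}(\f)\ge e^{-2hm}\ge e^{-\epsilon_1t}.
\]
The kernel $k_1=\hat a_{[h]}$ lies between $\alpha n/2$ and $2\alpha n$, and $\hat a_\emptyset\ge\beta n/4\ge Dk_1$. Hence a uniform tuple of type $\hat a$ can be generated in three stages: choose its frame, choose $k_1$ disjoint $D$-sets outside the frame, and take a uniform transversal of these sets as the kernel. Fix the first two stages so that the transversals giving a tuple in $\f^h$ form a family $\A\subseteq[D]^{k_1}$ with $\mu(\A)\ge e^{-\epsilon_1t}$.

Define $\vec p$ by $p_{[h]}=t$ and $p_I=a_I-ba'_I<b$ for $2\le|I|<h$. As $b\le n/m$ and $m$ is large,
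\[
|\vec p\,|\le2^hb+t\le\frac{\alpha n}{100h}\le\frac{k_1}{32h}.
\]
By Proposition~\ref{prop:partite}, some $K_1,\ldots,K_h\in\A$ have profile $\vec p$. Adding $K_i$ to the $i$th set of the frame, for each $i$, gives members of $\f$ with the profile of $\h$. Thus $\pi(n,\h)\le2e^{-\epsilon m}\le e^{-c(t+1)}$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

Each edge has at most $\chi(\h)$ central vertices, and so at least $\delta k$ private ones. In particular $k-t\ge\delta k$. The $k$-sets containing $t+1$ fixed points form an $\h$-free family of density
\[
\prod_{j=0}^t\frac{k-j}{n-j}\ge\Big(\frac{\delta k}n\Big)^{t+1}.
\]
This is the lower bound.

If $n/k$ is bounded in terms of $h$ and $\delta$, the upper bound follows from Theorem~\ref{thm:dense}. Otherwise let $D$ be the largest multiple of $r$ with $D\le n/k$, so that $D$ is large and $D\ge\sqrt{n/k}$. Choosing $k$ random disjoint $D$-sets shows that every $\f\subseteq\binom{[n]}k$ contains a copy of some $\A\subseteq[D]^k$ with $\mu(\A)\ge\mu(\f)$. So it suffices to show, for small $c=c(h,\delta)$, that if $\mu(\A)\ge D^{-c(t+1)}$ then $\A$ realizes the profile $\vec p$ of $\h$.

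If $c(t+1)\le c_0$, this is Lemma~\ref{lem:box}. Otherwise put $\ell=c(t+1)/c_0\ge1$. By taking $c$ small, we make $t$ as large, and $\ell/t$ as small, as we wish.

Apply Lemma~\ref{lem:trim}. Then put $t'=\lfloor\delta t/(16h)\rfloor$, and fix $t-t'$ coordinates using Observation~\ref{obs}(1). It remains to show that a family $\A''\subseteq[D]^{V''}$ realizes a profile $\vec p\,''$, where
\[
\mu(\A'')\ge D^{-C_2\ell},\qquad|V''|\ge\delta k\ge\delta t,\qquad p''_{[h]}=t',\qquad|\vec p\,''|\le t'+C_2\ell\le\frac{|V''|}{8h}.
\]
Apply Lemma~\ref{lem:inside} with $C_2\ell$ in place of $\ell$. The type $\vec a$ that it provides satisfies the hypotheses of Theorem~\ref{thm:dense} with $1/(8h)$ in place of $\delta$. Hence $\pi(\vec a)\le e^{-c'(t'+1)}$ for some $c'=c'(h)$. This is less than $e^{-C_3C_2\ell}$ when $c$ is small, and so $\A''$ realizes $\vec p\,''$. \qed

\subsection{Proof of Theorem~\ref{thm:hitting}}

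Let $\mu=\nu_1^{\otimes n}(\f)$, which we may assume is positive. If $m$ is a multiple of the common denominator of the masses of $\nu$, then $m\nu$ is a type of $k'$-subsets of $[m]$, where $k'=m\nu_1(1)$. By Theorem~\ref{thm:linear}, $\pi(m\nu)\le e^{-\epsilon m}$ with $\epsilon=\epsilon(\nu)$. Choose such an $m=O_\nu(\log(2/\mu))$ with $e^{-\epsilon m}\le\mu/2$.

Let $\psi\colon[n]\to[m]$ be a uniformly random map. For each $Y\in\binom{[m]}{k'}$, the set $\psi^{-1}(Y)$ has law $\nu_1^{\otimes n}$. So with probability at least $\mu/2$, the family $\{Y:\psi^{-1}(Y)\in\f\}$ contains a tuple of type $m\nu$. There are at most $2^{hm}$ such tuples, and the preimage of each has the law of $(\mathbf A_1,\ldots,\mathbf A_h)$. The probability in the theorem is therefore at least $2^{-hm}\mu/2\ge(\mu/2)^C$. \qed

\subsection{Concluding remark}

It is natural to ask whether the upper bound of Theorem~\ref{thm:main} can be improved to $(Ck/n)^{t+1}$, with $C=C(h,\delta)$. This is likely to be difficult. Let $\phi$ be the largest size of a $(t+1)$-uniform family with no sunflower of $h$ petals. When $\h$ is a sunflower, a construction from~\cite{FF} gives $\ex(n,\h)\ge(\phi-o(1))\binom n{k-t-1}$ as $n\to\infty$. So such an improvement would imply the Erd\H{o}s--Rado sunflower conjecture.

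\end{document}
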